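\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\bs}{\mathbf{S}}
\newcommand{\ks}{\mathbf{K}_\sigma}
\newcommand{\eks}{E_{\ks}}
\newcommand{\fac}{\mathbf{f}}
\newcommand{\vr}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Th}{\operatorname{Th}}

\begin{document}

\title[Subspace structure of Banach lattices]{Subspace structure of Banach
lattices: the least possible complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a separable Banach lattice, or a space with an unconditional
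finite dimensional decomposition. We prove that either $X$ is isomorphic to
a Hilbert space, or the complete $\ks$ equivalence relation is Borel reducible
to isomorphism between the subspaces of $X$. The same reduction works for
complemented biembeddability and for uniform homeomorphism. For isomorphism,
the bound is attained.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{intro}

For a separable Banach space $X$, let $\bs(X)$ be the standard Borel space of
its infinite dimensional closed subspaces. If $X$ is {\it Hilbertian}
(isomorphic to a Hilbert space), isomorphism on $\bs(X)$ has a single class.
If $X$ is universal, it is a complete analytic equivalence relation
\cite{FLR}. Oikhberg and Rosendal \cite{OR} asked how simple a non-trivial
relation of this kind can be. They found operator spaces for which complete
isomorphism of subspaces is complete $\ks$, and left the Banach space
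problem open.

We solve this problem for spaces with unconditional structure: the least
non-trivial complexity is exactly that of the complete $\ks$ relation.
By \cite{Ro}, the latter can be realized on
$\Xi = \prod_{n \geq 1} \{0, \ldots, n-1\}$ by
$$
t \, \eks \, s \iff \sup_n |t_n - s_n| < \infty .
$$
All spaces in this paper are real, and UFDD stands for unconditional finite
dimensional decomposition. Our main result is the lower estimate.

\begin{theorem}\label{main}
Suppose a separable Banach space $X$ has a non-Hilbertian subspace with a UFDD.
Then there is a Borel map $t \mapsto Y_t$ from $\Xi$ to $\bs(X)$ such that,
for $t, s \in \Xi$, the following are equivalent:
\begin{enumerate}
\item $t \, \eks \, s$.
\item $Y_t$ and $Y_s$ are isomorphic.
\item $Y_t$ and $Y_s$ embed complementably into each other.
\item $Y_t$ and $Y_s$ are uniformly homeomorphic.
\item $Y_t$ and $Y_s$ have isomorphic ultrapowers.
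\end{enumerate}
\end{theorem}

\begin{corollary}\label{lattices}
Suppose $X$ is an infinite dimensional separable Banach lattice, or a space
with a UFDD (for instance, with an unconditional basis). The following are
equivalent:
\begin{enumerate}
\item $X$ is isomorphic to $\ell_2$.
\item Isomorphism on $\bs(X)$ is Borel reducible to the orbit relation of a
Borel action of a Polish group.
\item $\eks$ is not Borel reducible to isomorphism on $\bs(X)$.
\end{enumerate}
\end{corollary}

A short ultrapower argument shows that no better lower estimate exists.

\begin{theorem}\label{sharp}
Let $X = (\sum_n \ell_{p_n}^{k_n})_2$, where $p_n \to 2$ and
$k_n^{|1/p_n - 1/2|} \to \infty$. Then isomorphism on $\bs(X)$ is Borel
bireducible with $\eks$.
\end{theorem}

Let us recall the earlier work. Ferenczi and Rosendal \cite{FR} call $X$
{\it ergodic} if the relation $E_0$ of eventual equality of binary sequences
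reduces to isomorphism on $\bs(X)$. They conjectured that all separable
non-Hilbertian spaces are ergodic. Anisca \cite{An} proved this for
asymptotically Hilbertian spaces, and Cuellar Carrera \cite{Cu} for spaces
failing type $2 - \vr$ or cotype $2 + \vr$ for some $\vr > 0$; see also
\cite{CRF}. The relation $E_0$ comes from an action of a countable group, and
lies far below $\eks$. The closest precursor of Theorem~\ref{main} is due to
Ferenczi and Galego \cite{FG}, who reduced $\eks$ to isomorphism between
subspaces of $c_0$, and of $\ell_p$ for $1 \leq p < 2$.

Theorem~\ref{main} does not cover every non-Hilbertian space. By the first
dichotomy of \cite{CRF}, any remaining space has a non-Hilbertian subspace
containing no direct sum of two non-Hilbertian subspaces. Our isomorphisms
are diagonal operators, and we do not know whether the conclusion holds for
all hereditarily indecomposable spaces.

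The proof has two main ingredients. The first is a family of subspaces with
two dimensional decompositions, built from four lattice norms. Such subspaces
were used by Komorowski and Tomczak-Jaegermann \cite{KT1, KT2} to disprove
local unconditional structure; see also \cite{CK}. We show that they carry
two invariants which survive factorization: a cross ratio, and a ``width''
which diagonal operators change at a linear rate. The second ingredient is
a dichotomy for Gaussian vectors, which supplies the four norms. It combines
concentration of measure, as in the Gaussian proof of Dvoretzky's theorem
\cite{Pi}, with a stabilization argument in the spirit of \cite{Ma}.
The idea of stabilizing over non-Hilbertian subspaces only is from \cite{CRF}.

Section~\ref{prelim} fixes the terminology. The subspaces built from four
norms are studied in Section~\ref{four}, and the Gaussian dichotomy is proved
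in Section~\ref{gauss}. In Section~\ref{lower} we construct the reductions.
Theorem~\ref{main} and Corollary~\ref{lattices} are deduced in
Section~\ref{proofs}, and Theorem~\ref{sharp} in Section~\ref{upper}.

\section{Background on lattices and factorization}\label{prelim}

A {\it sequence lattice} is a Banach space with a normalized
$1$-unconditional basis $(e_k)$, finite or infinite. Its vectors are viewed as
functions of $k$, and are multiplied pointwise. A {\it sublattice} is the
closed span of disjoint, finitely supported vectors. For a sequence lattice
$E$, let $\Delta(E)$ be the least $K \in [1, \infty]$ with
$K^{-1} \|a\|_2 \leq \|a\| \leq K \|a\|_2$ for all finitely supported $a$.
Then $E$ is Hilbertian if and only if $\Delta(E) < \infty$. The sequence
lattice $E(\ell_2^m)$ consists of the families $h = (h_i)$ in $\ell_2^m$,
normed by the $E$-norm of $|h| = (\|h_i\|_2)$. We call the copies of
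$\ell_2^m$ its {\it rows}.

We write $d(F)$ for the Banach--Mazur distance from $F$ to a Hilbert space.
A {\it tail} of a space with a basis, or a UFDD, is the closed span of all
terms from some point on. Such a space is {\it asymptotically Hilbertian} if
there is $K$ such that, for every $n$, all subspaces $F$ of dimension at most
$n$ of some tail satisfy $d(F) \leq K$.

For finite dimensional $F$, let $\fac(F,Z)$ be the infimum of $\|S\| \|T\|$
over all $T : F \to Z$ and $S : Z \to F$ with $ST = I_F$. Write $Y \prec Z$ if
there is $M$ such that $\fac(F, \ell_2(Z)) \leq M \, \fac(F,Y)$ for all finite
dimensional $F$. This relation is not affected by renormings.

\begin{lemma}\label{local}
We have $Y \prec Z$ if $Y$ embeds complementably into $Z$, if $Y$ and $Z$ are
uniformly homeomorphic, or if they have isomorphic ultrapowers.
\end{lemma}

\begin{proof}
The first case is clear. In the other two, some ultrapowers $Y_\U$ and $Z_\U$
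are Lipschitz isomorphic \cite{HM}, say with distortion $M$. If
$\fac(F,Y) < c$, then $I_F$ factors through $Z_\U$ by Lipschitz maps, with
constant $Mc$. By \cite{JMS}, a linear operator between finite dimensional
spaces which factors through a Banach space $W$ by Lipschitz maps factors
linearly through $L_2([0,1],W)$, with the same factorization constant.
Approximating by simple functions, we get
$\fac(F, \ell_2^N(Z_\U)) \leq 2Mc$ for some $N$. Finally,
$\ell_2^N(Z_\U) = (\ell_2^N(Z))_\U$, and $\fac(F, W_\U) = \fac(F,W)$ for
every $W$, by the local duality of ultrapowers \cite[Section 7]{He}.
\end{proof}

\section{Subspaces built from four norms: basic facts}\label{four}

In this section, $C$ and $c$ denote positive absolute constants, which may
change from line to line. The indices $j$ and $l$ run over $\{1,2,3,4\}$.

A {\it system} in a sequence lattice $X$ is a family $(y_i^j)$ of non-zero,
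pairwise disjoint, finitely supported vectors, where $i$ runs over a finite
set $I$. It defines four lattice norms $\|a\|_{(j)} = \|\sum_i a_i y_i^j\|$
on $\R^I$. Its {\it width} is
\begin{equation}\label{width}
w = \min_{I = I_1 \sqcup \ldots \sqcup I_4} \ \max
\Big\{ \frac{\|a\|_{(j)}}{\max_{l \neq j} \|a\|_{(l)}} :
1 \leq j \leq 4, \ 0 \neq a \in \R^{I_j} \Big\} .
\end{equation}
We call $X$ {\it wide} if each of its tails contains systems of arbitrarily
large width. The following example uses a grid, as in \cite{KT2}.

\begin{lemma}\label{grid}
If $E$ is an $n$-dimensional sequence lattice and $m \geq 4n^3$, then
$E(\ell_2^m)$ contains a system of width at least $\Delta(E)/4$.
\end{lemma}

\begin{proof}
Let $I = \{1, \ldots, n\}^4$, and choose distinct basis vectors $y_i^j$ so
that $y_i^j$ lies in the row $i_j$. Fix a partition $(I_j)$ of $I$, and put
$\Delta = \Delta(E)$.

Suppose first that some $b \geq 0$ has $\|b\| = 1$ and $\|b\|_2 = 1/\Delta$.
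Let $b^* \geq 0$ be a norming functional for $b$, so that $\nu = b b^*$ is a
probability measure. Pick $j$ with $\nu^{\otimes 4}(I_j) \geq 1/4$. Some line
in the $j$-th direction meets $I_j$ in a set of $\nu$-measure at least $1/4$.
Let $a_i = b_{i_j}$ on this set, and $a_i = 0$ elsewhere. Then
$\|a\|_{(j)} \geq 1/4$, while $\|a\|_{(l)} = \|a\|_2 \leq 1/\Delta$ for
$l \neq j$.

Otherwise, some $b \geq 0$ has $\|b\|_2 = 1$ and $\|b\| = 1/\Delta$. Let
$\nu = b^2$. For some $j$, some hyperplane $\{i_j = \mathrm{const}\}$ meets
$I_j$ in a set of $\nu^{\otimes 3}$-measure at least $1/4$. Let
$a_i = \prod_{l \neq j} b_{i_l}$ on this set, and $a_i = 0$ elsewhere. Then
$\|a\|_{(j)} = \|a\|_2 \geq 1/2$, while $\|a\|_{(l)} \leq \|b\| = 1/\Delta$
for $l \neq j$.
\end{proof}

Let $V = \R^2$, with the Euclidean norm $|\cdot|$. For $\lambda \in [3,4]$,
let $\Phi_\lambda$ consist of the functionals
$$
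\phi_1(x,y) = x, \quad \phi_2(x,y) = y, \quad \phi_3(x,y) = x - y, \quad
\phi_4(x,y) = x - \lambda y ,
$$
and let $v_j$ be a unit vector in $\ker \phi_j$. The four lines $\R v_j$ have
cross ratio $\lambda$, and the angles between them are at least $c$. Given a
system and a {\it label} $\lambda$, the {\it associated space} is
$$
F = \Big\{ \sum_{i,j} \phi_j(z_i) y_i^j : z = (z_i) \in V^I \Big\} \subset X .
$$
We identify $F$ with $V^I$.

More generally, suppose each of the sets $\Psi_1, \Psi_2, \ldots$ is either
some $\Phi_\mu$, or a three element subset of some $\Phi_\mu$. A
{\it cell space} is the completion of the finitely supported sequences
$(z_k)$ in $V$ under a norm
$$
\|z\| = \big\| (\psi(z_k))_{k, \, \psi \in \Psi_k} \big\|_L ,
$$
where $\| \cdot \|_L$ is a lattice norm. The copies of $V$ (finitely or
infinitely many) are its {\it cells}, and they form a UFDD. The {\it gap} of
$\Psi$ from $\lambda$ is $|\lambda - \mu|$ if $\Psi = \Phi_\mu$, and $1$ if
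$\Psi$ has three elements. The gap of a cell space is the infimum of the gaps
of its sets $\Psi_k$. If $Z$ is a cell space, then so is $\ell_2(Z)$, with the
same gap.

\begin{lemma}\label{three}
The space $F$ associated with a system of width $w$ is $C(1+w)$-isomorphic to
a cell space in which every $\Psi_k$ has three elements.
\end{lemma}

\begin{proof}
Let $(I_j)$ be a partition attaining the minimum in \eqref{width}. Put
$\theta_j(v) = \sum_{l \neq j} |\phi_l(v)|$, and
$$
\|z\|' = \Big\| \sum_j \sum_{i \in I_j}
\Big( \theta_j(z_i) y_i^j + \sum_{l \neq j} \phi_l(z_i) y_i^l \Big) \Big\| .
$$
This is a norm of the required kind. Since $|\phi_j| \leq C \theta_j$, we have
$\|z\| \leq C \|z\|'$. For the converse, it suffices to show that
$a = (|z_i|)_{i \in I_j}$ satisfies $\|a\|_{(j)} \leq C (1+w) \|z\|$.

Every $v \in V$ satisfies $|\phi_l(v)| \geq c|v|$ for all but at most one $l$.
Write $a = a' + a''$, where $a'$ is the restriction of $a$ to the set on which
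$|\phi_j(z_i)| \geq c |z_i|$. Then $\|a'\|_{(j)} \leq \|z\|/c$. Also
$\|a''\|_{(l)} \leq \|z\|/c$ for every $l \neq j$, and hence
$\|a''\|_{(j)} \leq w \|z\|/c$.
\end{proof}

We now prove a matching lower estimate. For $v \in V$ and $f \in V^*$, set
$$
\pi_\Psi(v,f) = \max \big\{ f(v') :
|\psi(v')| \leq |\psi(v)| \text{ for all } \psi \in \Psi \big\} .
$$
This is positively homogeneous in each variable, and
$\pi_\Psi(v,f) \geq |f(v)|$.

\begin{lemma}\label{cross}
Let $\phi_j$ and $v_j$ correspond to $\lambda$, and let $\Psi$ have gap $\rho$
from $\lambda$. Then, for all linear maps $A, B : V \to V$,
$$
\rho \, |\tr(BA)| \leq C \sum_j \pi_\Psi(A v_j, \phi_j B) .
$$
\end{lemma}

\begin{proof}
Denote the sum by $\eta$. We may assume that $\tr(BA) = 2$. As $\rho \leq 1$,
we may also assume that $\eta$ is less than a small absolute constant. The
inequalities $|\phi_j(BA v_j)| \leq \eta$ for $j = 1,2$ bound the off-diagonal
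entries of $BA$. The one for $j = 3$ then bounds the difference of the
diagonal entries. Thus $\|BA - I_V\| \leq C\eta$, and $A$ is invertible.

Let $\delta_j = \min_{\psi \in \Psi} |\psi(A v_j)|/|\psi A|$. If
$|v| \leq \delta_j$, then $|\psi(Av)| \leq |\psi(A v_j)|$ for all
$\psi \in \Psi$, so $|\phi_j(BAv)| \leq \eta$. Since $|\phi_j BA| \geq 1/2$,
we get $\delta_j \leq 2\eta$. Therefore each line $\R v_j$ makes an angle of
at most $C\eta$ with one of the lines $A^{-1}(\ker \psi)$, $\psi \in \Psi$.

Different values of $j$ require different functionals $\psi$. Hence $\Psi$ has
four elements, say $\Psi = \Phi_\mu$. The cross ratio is preserved by $A$, and
is Lipschitz on uniformly separated quadruples of lines. So $\lambda$ is
within $C\eta$ of one of the numbers
$$
\mu, \quad \frac1\mu, \quad 1 - \mu, \quad \frac{1}{1-\mu}, \quad
\frac{\mu}{\mu - 1}, \quad \frac{\mu - 1}{\mu} .
$$
The last five are at most $3/2$. Consequently,
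$\rho = |\lambda - \mu| \leq C\eta$.
\end{proof}

\begin{lemma}\label{square}
Let $Z$ be a cell space. Suppose finite families $(z_i) \subset Z$ and
$(f_i) \subset Z^*$ satisfy $\|\sum_i \pm z_i\| \leq \alpha$ and
$\|\sum_i \pm f_i\| \leq \beta$ for all signs. Denote their components in
the $k$-th cell by $z_{ik}$ and $f_{ik}$. Then
$$
\sum_{i,k} \pi_{\Psi_k}(z_{ik}, f_{ik}) \leq 4 \alpha \beta .
$$
\end{lemma}

\begin{proof}
We may assume that there are finitely many cells. Let $(\vr_i)$ be independent
random signs, and set
$$
Q_k = \Big\{ v \in V : \psi(v)^2 \leq \sum_i \psi(z_{ik})^2
\text{ for all } \psi \in \Psi_k \Big\} .
$$
Suppose $q = (q_k)$, with $q_k \in Q_k$. By Khintchine's inequality,
$|\psi(q_k)| \leq \sqrt2 \, \E |\psi(\sum_i \vr_i z_{ik})|$. As
$\| \cdot \|_L$ is a lattice norm, $\|q\| \leq \sqrt2 \alpha$. The same is true
of $(\pm q_k)$, so Khintchine's inequality also gives
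$$
\sum_k \Big( \sum_i f_{ik}(q_k)^2 \Big)^{1/2} \leq
\sqrt2 \, \E \sum_k \Big| \sum_i \vr_i f_{ik}(q_k) \Big| \leq 2 \alpha \beta .
$$
Thus the numbers $b_k = \max_{v \in Q_k} (\sum_i f_{ik}(v)^2)^{1/2}$ add up
to at most $2\alpha\beta$.

Let $z'_{ik}$ attain the maximum defining $\pi_{\Psi_k}(z_{ik}, f_{ik})$. If
$\|a\|_2 \leq 1$, then $\sum_i a_i z'_{ik} \in Q_k$. Hence the matrix
$(f_{ik}(z'_{i'k}))_{i,i'}$ has operator norm at most $b_k$. Its rank is at
most $2$, so its trace $\sum_i \pi_{\Psi_k}(z_{ik}, f_{ik})$ is at most
$2 b_k$.
\end{proof}

\begin{proposition}\label{rigid}
Let $F$ be associated with a system of width $w$ and a label $\lambda$. For
$e = 1,2$, let $Z_e$ be a cell space with gap at least $\rho_e > 0$ from
$\lambda$, and let $T^e : F \to Z_e$ and $S^e : Z_e \to F$ be operators. If
$S^1 T^1 + S^2 T^2 = I_F$, then
$$
w \leq C \sum_e \rho_e^{-1} \|S^e\| \|T^e\| .
$$
\end{proposition}

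\begin{proof}
Write $T^e_{ki}$ and $S^e_{ik}$ for the $2 \times 2$ blocks of these operators,
and $\Psi_k^e$ for the sets defining $Z_e$. Put
$$
P_j(i) = \sum_e \rho_e^{-1} \sum_k
\pi_{\Psi_k^e}(T^e_{ki} v_j, \phi_j S^e_{ik}) .
$$
For each $i \in I$ we have $\sum_{e,k} \tr(S^e_{ik} T^e_{ki}) = 2$. By
Lemma~\ref{cross}, there is a partition $(I_j)$ of $I$ with $P_j(i) \geq c$ for
$i \in I_j$. By \eqref{width}, we can find $j$ and $a \geq 0$, supported on
$I_j$, such that $\|a\|_{(j)} = 1$ and $\|a\|_{(l)} \leq 1/w$ for $l \neq j$.
Let $a^* \geq 0$ be a norming functional for $a$ with respect to
$\| \cdot \|_{(j)}$.

Since $\phi_j(v_j) = 0$, the vectors $(\pm a_i v_j)_{i \in I}$ have norm at
most $C/w$ in $F$. The functionals $z \mapsto \sum_i \pm a_i^* \phi_j(z_i)$
have norm at most $1$ on $F$. Transport these vectors by $T^e$ and these
functionals by $(S^e)^*$, and apply Lemma~\ref{square}. We obtain
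$$
c \leq \sum_i a_i a_i^* P_j(i) \leq
\frac{C}{w} \sum_e \rho_e^{-1} \|S^e\| \|T^e\| ,
$$
as required.
\end{proof}

\section{Gaussian vectors and wide lattices}\label{gauss}

The goal of this section is the following result.

\begin{theorem}\label{dichotomy}
Every non-Hilbertian sequence lattice has a subspace isomorphic either to a
wide sequence lattice, or to a non-Hilbertian, asymptotically Hilbertian one.
\end{theorem}

Let $\gamma = (\gamma_k)$ be a sequence of independent standard Gaussian
variables. For a finitely supported vector $x$ of a sequence lattice $X$, set
$$
\|x\|_\gamma = \E \|\gamma x\| , \qquad
\sigma(x) = \sup \{ \|b x\| : \|b\|_2 \leq 1 \} .
$$
We say that $X$ has {\it property} (G) if there are finite dimensional
sequence lattices $E_r$, with $\Delta(E_r) \to \infty$, for which the following
holds. For every $r$ and $\vr > 0$, every tail of $X$ contains disjoint finitely
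supported vectors $x_i$, indexed by the basis of $E_r$, such that
$x_a = \sum_i a_i x_i$ satisfies
\begin{equation}\label{G}
\tfrac12 \|a\| \leq \|x_a\|_\gamma \leq 2 \|a\| , \qquad
\sigma(x_a) \leq \vr \|a\| \qquad (a \in E_r) .
\end{equation}
Theorem~\ref{dichotomy} follows from the next two propositions.

\begin{proposition}\label{flat}
Every non-Hilbertian sequence lattice $X$ has either a sublattice with
property {\rm (G)}, or a non-Hilbertian, asymptotically Hilbertian sublattice.
\end{proposition}

\begin{proof}
Suppose first that $X$ satisfies no lower $q$-estimate with $q < \infty$. By
\cite[Theorem 1.f.12]{LT}, after passing to a sublattice we may assume that
$\|x\| \leq \frac32 \|x\|_\infty$ on arbitrarily long intervals of the basis.
In such an interval take disjoint sets $B_1, \ldots, B_r$ of size $m$. Let
$x_i = 1_{B_i}/\mu_m$, where
$\mu_m = \E \max_{k \leq m} |\gamma_k| \sim \sqrt{2 \log m}$. For large $m$,
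\eqref{G} holds with $E_r = \ell_\infty^r$.

We may thus assume that $X$ is $q$-concave for some $q < \infty$
\cite[Theorem 1.f.7]{LT}. Then $\| \cdot \|_\gamma$ is equivalent to
$\| \cdot \|$. Call $x$ {\it $\vr$-flat} if $\|x\|_\infty \leq \vr \|x\|$.
Linear combinations of disjoint $\vr$-flat vectors are $\vr$-flat. If
$\|b\|_2 \leq 1$, the coordinates of $b$ of modulus greater than $\sqrt\vr$
have $\ell_1$-norm at most $1/\sqrt\vr$. Hence
$\sigma(x) \leq 2 \sqrt\vr \|x\|$ for $\vr$-flat $x$.

Suppose that for every $K$ there is $n$ such that, for every $\vr$, every tail
contains $n$ disjoint $\vr$-flat vectors spanning a sublattice with
$\Delta > K$. Normalize these vectors in $\| \cdot \|_\gamma$. As $\vr \to 0$
and the tails shrink, the norms $a \mapsto \|x_a\|_\gamma$ on $\R^n$ have a
limit point. These limits, for $K = 1, 2, \ldots$, witness (G).

Otherwise there is $K$ such that, for every $n$, any $n$ disjoint and
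sufficiently flat vectors in some tail span a sublattice with $\Delta \leq K$.
Recall that a $d$-dimensional subspace of a sequence lattice is $2$-isomorphic
to a subspace of a sublattice whose dimension is bounded in terms of $d$.
(Take an Auerbach basis $(b_p)$, and approximate the ratios
$b_p/\sum_{p'} |b_{p'}|$ uniformly by simple functions.) It follows that every
normalized disjoint sequence $(y_p)$ with $\|y_p\|_\infty \to 0$ spans an
asymptotically Hilbertian sublattice.

Assume, for a contradiction, that all these sublattices are Hilbertian. Then
there are $M$, $\vr > 0$ and a tail in which every finite disjoint family of
$\vr$-flat vectors spans a sublattice with $\Delta \leq M$. Indeed, otherwise
we could concatenate counterexamples with $M = 1/\vr \to \infty$. By
$q$-concavity, there is $L$ such that $1_B$ is $\vr$-flat whenever $|B| = L$.

Let $a \geq 0$ be finitely supported in that tail. List its coordinates in
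non-increasing order, adding zeros if needed, and cut the list into groups
$B_1, \ldots, B_m$ of size $L$. Let $b_p$ be the maximum of $a$ on $B_p$, and
$b_{m+1} = 0$. Then
$$
\sum_p b_{p+1} 1_{B_p} \leq a \leq \sum_p b_p 1_{B_p} , \qquad b_1 \leq \|a\| .
$$
So both $\|a\|$ and $\|a\|_2$ are equivalent to $(\sum_p b_p^2)^{1/2}$, with
constants depending only on $L$ and $M$. Thus $X$ is Hilbertian, a
contradiction.
\end{proof}

Property (G) lets us embed each $E_r(\ell_2^m)$ into $X$ by a Gaussian matrix.
However, the union of the bases of these copies need not be unconditional, so
Lemma~\ref{grid} does not suffice. The next proof shows that, when
unconditionality cannot be arranged, $X$ itself is wide.

\begin{proposition}\label{game}
A sequence lattice $X$ with property {\rm (G)} has a subspace isomorphic to a
wide sequence lattice.
\end{proposition}

\begin{proof}
{\it Step 1: concentration.}
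Index the bases of the spaces $E_r$ by disjoint sets $N_r$. Put
$m_r = 4|N_r|^3$ and $G_r = E_r(\ell_2^{m_r})$. Choose families
$(x_i)_{i \in N_r}$, supported on successive intervals, which satisfy \eqref{G}
with numbers $\vr_r$ to be specified. For $i \in N_r$ and $k \in \supp x_i$,
let $g_k$ and $g'_k$ be standard Gaussian vectors in $\ell_2^{m_r}$, all
independent. Define $u_r : G_r \to X$ by
$$
u_r h = \sum_{i \in N_r} \sum_k \langle h_i, g_k \rangle \, x_i(k) \, e_k ,
$$
and define $u'_r$ in the same way from $(g'_k)$. Each of $u_r h$ and $u'_r h$
is distributed as $\gamma x_{|h|}$. In particular,
$\E \|u_r\| \leq 2 \dim G_r$.

Let $\Phi$ be an $L$-Lipschitz function on $X \oplus_1 X$, and let $h, h'$ lie
in the unit ball of $G_r$. By \eqref{G}, $\Phi(u_r h, u'_r h')$ is a
$2 L \vr_r$-Lipschitz function of the Gaussian variables. By the Gaussian
Poincar\'e inequality, its standard deviation is at most $2 L \vr_r$. If the
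ball has an $\eta$-net of size $M$, it follows that
$$
\E \sup_{h,h'} \big| \Phi(u_r h, u'_r h') - \E \Phi(u_r h, u'_r h') \big|
\leq 2 L \vr_r M^2 + 8 L \eta \dim G_r .
$$
Choose $\eta$, and then $\vr_r$, so that the right side is at most $2^{-r} L$.
These choices do not depend on $\Phi$. Apply the estimate to the translates of
$\Phi$ by a countable dense set. We conclude that, for each Lipschitz $\Phi$,
almost surely
\begin{equation}\label{conc}
\lim_r \sup_{\|h\|, \|h'\| \leq 1}
\big| \Phi(z + (u_r h, u'_r h')) - \E \Phi(z + (u_r h, u'_r h')) \big| = 0
\end{equation}
for all $z \in X \oplus_1 X$, uniformly on compact sets.

From now on, $\gamma_k$ and $\gamma'_k$ are the first coordinates of $g_k$ and
$g'_k$. For $a$ finitely supported on $N = \bigcup_r N_r$, put
$\Gamma a = (\gamma x_a, \gamma' x_a)$. If $a \in E_r$, then
$\Gamma a = (u_r h, u'_r h)$ for $h_i = (a_i, 0, \ldots, 0)$. Moreover, if
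$h, h' \in G_r$ and $|h| = |h'| = a$, then both $(u_r h, u'_r h')$ and
$(u'_r h', u_r h)$ are distributed as $\Gamma a$.

\smallskip
{\it Step 2: stabilization.}
For $J \subset N$, let $E_r^J$ and $G_r^J$ be the parts of $E_r$ and $G_r$
supported on $J$. Call $J$ {\it large} if $\sup_r \Delta(E_r^J) = \infty$. In
any finite partition of a large set, one piece is large. Write $\subset^*$ for
inclusion modulo finite sets. By diagonalization, every countable
$\subset^*$-decreasing family of large sets has a large lower bound.

For an $L$-Lipschitz function $\Phi$ on $X \oplus_1 X$, define
$$
\D_J \Phi(z) = \limsup_r \ \max \big\{ \E \Phi(z + \Gamma a) :
a \in E_r^J , \ \|a\| \leq 1 \big\} .
$$
This function is $L$-Lipschitz, and $\D_J \Phi \geq \Phi$. If $J' \subset^* J$,
then $\D_{J'} \Phi \leq \D_J \Phi$. Recall that a monotone transfinite sequence
of distinct continuous functions on a separable space is countable. Hence
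every large set contains a large $J$ such that $\D_{J'} \Phi = \D_J \Phi$ for
all large $J' \subset^* J$.

Fix $K > 3$, and let $\Theta_0(x,x') = \|x'\| - K \|x\|$ and $J_0 = N$. We
construct increasing $K$-Lipschitz functions $\Theta_\xi$ and
$\subset^*$-decreasing large sets $J_\xi$, for countable ordinals $\xi$. At a
successor step, choose $J_{\xi+1}$ and $\Theta_{\xi+1}$ so that
\begin{equation}\label{stable}
\Theta_{\xi+1} = \D_J \Theta_\xi \quad
\text{for every large } J \subset^* J_{\xi+1} .
\end{equation}
At a limit step, take the supremum of the functions and a large lower bound of
the sets. We stop as soon as $\Theta_\xi(0) > 0$; until then all the functions
vanish at $0$, so the suprema are finite. Note that none of these objects is
random. At some countable stage, one of two things happens:
\begin{enumerate}
\item[(a)] $\Theta_\xi(0) = 0$ and $\Theta_{\xi+1} = \Theta_\xi$;
\item[(b)] $\Theta_\xi(0) > 0$.
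\end{enumerate}

\smallskip
{\it Step 3: suppose {\rm (a)} occurs for some $K$.}
Put $\Theta = \Theta_\xi$ and $J = J_{\xi+1}$. Then $\Theta \geq \Theta_0$,
$\Theta(0) = 0$, and $\D_J \Theta = \Theta$. Fix a sample point at which
\eqref{conc} holds for the four functions $\Theta(x,x')$, $\Theta(x',x)$,
$\|x\|$ and $\|x'\|$.

We choose $r_1 < r_2 < \ldots$ inductively. At stage $p$, let $Q_p$ be the
compact set of all pairs
$(\sum_{q < p} u_{r_q} h^q, \sum_{q < p} u'_{r_q} \tilde h^q)$ with
$\|h^q\|, \|\tilde h^q\| \leq 1$, together with the same pairs in reverse
order. By \eqref{G}, \eqref{conc} and the equality $\D_J \Theta = \Theta$,
every sufficiently large $r$ has the following two properties. First,
\begin{equation}\label{block}
\tfrac14 \|h\| \leq \|u_r h\|, \, \|u'_r h\| \leq 3 \|h\| \qquad (h \in G_r) .
\end{equation}
Second, if $z \in Q_p$, and $h, h'$ in the unit ball of $G_r^J$ satisfy
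$|h| = |h'|$, then
\begin{equation}\label{super}
\max \big\{ \Theta(z + (u_r h, u'_r h')) , \,
\Theta(z + (u'_r h', u_r h)) \big\} \leq \Theta(z) + 2^{-p} .
\end{equation}
Let $r_p$ be such an $r$ with $\Delta(E_r^J) \geq p$.

Let $G$ be the algebraic direct sum of the spaces $G_{r_p}^J$, and let
$u, u' : G \to X$ be the sums of the operators $u_{r_p}$ and $u'_{r_p}$. Suppose
$h, h' \in G$ satisfy $|h| = |h'|$, and the largest norm of a component of $h$
equals $1$. Adding up the inequalities \eqref{super} and using
$\Theta \geq \Theta_0$, we obtain
$$
\|u' h'\| \leq K \|u h\| + 1 , \qquad \|u h\| \leq K \|u' h'\| + 1 .
$$
By \eqref{block}, both $\|uh\|$ and $\|u'h'\|$ are at least $1/4$, so they
differ by a factor of at most $K + 4$. By homogeneity, this is true whenever
$|h| = |h'|$. Using it twice gives
$$
\|u h'\| \leq (K+4) \|u' h\| \leq (K+4)^2 \|u h\| \qquad (|h| = |h'|) .
$$

Let $\|h\|_G$ be the supremum of $\|u h'\|$, where $h'$ is obtained from $h$
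by an orthogonal transformation in each row. This norm is equivalent to
$\|uh\|$, and it makes the natural basis of $G$ $1$-unconditional. After
normalizing the basis, the completion of $G$ is thus a sequence lattice which
embeds into $X$. By \eqref{block} and Lemma~\ref{grid}, its $p$-th summand
contains a system of width at least $p/48$. Hence this lattice is wide.

\smallskip
{\it Step 4: suppose {\rm (b)} occurs for every $K$.}
We show that $X$ is wide. Fix $K$ and the corresponding $\xi$. We claim that,
almost surely,
\begin{equation}\label{claim}
\text{every large } J \subset J_\xi \text{ supports some } a
\text{ with } \|\gamma' x_a\| > K \|\gamma x_a\| ,
\end{equation}
where $a$ is finitely supported.

Indeed, almost surely \eqref{conc} holds for all the countably many functions
$\Theta_\zeta$, $\zeta \leq \xi$. Fix such a sample point, and a large
$J \subset J_\xi$. Suppose $\Theta_\zeta(z) > 0$, where $0 < \zeta \leq \xi$.
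Then $\Theta_{\zeta'}(z + \Gamma a) > 0$ for some $\zeta' < \zeta$ and some $a$
finitely supported on $J$. For limit $\zeta$ we take $a = 0$. For successor
$\zeta$ this follows from \eqref{stable} and \eqref{conc}. Starting from
$z = 0$ and $\zeta = \xi$, we reach $\zeta = 0$ in finitely many steps. As
$\Gamma$ is linear, this proves \eqref{claim}.

For $1 \leq j \leq 4$, let $(\gamma^j_k, \tilde\gamma^j_k)$ be the rotation of
$(\gamma_k, \gamma'_k)$ by the angle $j\pi/4$. By rotation invariance, we can
fix a sample point at which \eqref{claim} holds for all four pairs
$(\gamma^j, \tilde\gamma^j)$. Let $R_k = |(\gamma_k, \gamma'_k)|$. Partition the
coordinates into sets $A_1, \ldots, A_4$ so that
$|\gamma_k^j| = \min_l |\gamma_k^l|$ on $A_j$. Off $A_j$, we then have
$|\gamma_k^j| \geq R_k \sin(\pi/8) \geq R_k/3$. The vectors
$y_i^j = R \, 1_{A_j} x_i$ are pairwise disjoint, and we define
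$\| \cdot \|_{(j)}$ from them as in Section~\ref{four}.

Suppose $\|\tilde\gamma^j x_a\| > K \eta$, where $\eta = \|\gamma^j x_a\|$.
Then $\|a\|_{(l)} \leq 3\eta$ for $l \neq j$, and
$K \eta < \|R x_a\| \leq \|a\|_{(j)} + 3\eta$. Therefore
\begin{equation}\label{test}
\|a\|_{(j)} > (K/3 - 1) \max_{l \neq j} \|a\|_{(l)} .
\end{equation}

Given a tail of $X$, let $J$ be the set of $i \in J_\xi$ for which $x_i$ lies
in that tail. In any partition $J = I_1 \sqcup \ldots \sqcup I_4$ some $I_j$ is
large, and so supports a vector satisfying \eqref{test}. By the compactness of
$\{1,2,3,4\}^J$, there is a finite $I \subset J$ such that every partition of
$I$ admits such an index $j$ and such a vector $a$. If some $y_i^j$ with
$i \in I$ vanish, replace them by small multiples of unused basis vectors in
the tail. This preserves the finitely many strict inequalities needed. We have
found a system of width greater than $K/3 - 1$.
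\end{proof}

\section{Isomorphic classification of subspaces: lower estimates}\label{lower}

Call a Borel map $t \mapsto Y_t$ from $\Xi$ to $\bs(X)$ a {\it scale} if
\begin{enumerate}
\item[(i)] $Y_t$ and $Y_s$ are isomorphic whenever $t \, \eks \, s$, and
\item[(ii)] $Y_t \prec Y_s$ implies $\sup_n (s_n - t_n) < \infty$.
\end{enumerate}
In both constructions below, $Y_t$ is the closed span of finite dimensional
spaces $F_n(t_n)$. For open $U \subset X$, the set
$\{t : Y_t \cap U \neq \emptyset\}$ is then open, so the map is Borel.

\begin{proposition}\label{wide_scale}
Every wide sequence lattice $X$ has a scale.
\end{proposition}

\begin{proof}
Choose systems of widths $w_n \geq 4^n$, supported on successive intervals.
Consider the $n$-th system $(y_i^j)$, with a partition $(I_j)$ attaining the
minimum in \eqref{width}. For $0 \leq \tau < n$, multiply $y_i^j$ by $2^{-\tau}$
if $i \in I_j$, and leave it unchanged otherwise. The new system has width
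exactly $2^{-\tau} w_n$. Indeed, the same partition gives the upper bound. The
lower bound holds because each of the four norms is multiplied by a factor
between $2^{-\tau}$ and $1$. Let $F_n(\tau)$ be the space associated with the
new system and the label $\lambda_n = 3 + 2^{-n}$.

If $t \, \eks \, s$, then a diagonal automorphism of $X$ maps $Y_t$ onto $Y_s$.

Now suppose $Y_t \prec Y_s$. Since $F_n(t_n)$ is contractively complemented in
$Y_t$, there is $M$ with $\fac(F_n(t_n), \ell_2(Y_s)) < M$ for all $n$. Let $W$
be the closed span of the spaces $F_m(s_m)$, $m \neq n$. Then $\ell_2(Y_s)$ is
the direct sum of $\ell_2(W)$ and $\ell_2(F_n(s_n))$, with contractive
projections. The first summand is a cell space with gap at least $2^{-n-1}$
from $\lambda_n$. By Lemma~\ref{three}, the second is
$C(1 + 2^{-s_n} w_n)$-isomorphic to a cell space with gap $1$. As
$2^{-s_n} w_n \geq 2^{n+1}$, Proposition~\ref{rigid} yields
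$$
2^{-t_n} w_n \leq C' M \big( 2^{n+1} + 1 + 2^{-s_n} w_n \big)
\leq 3 C' M \, 2^{-s_n} w_n ,
$$
with an absolute constant $C'$. Hence $s_n - t_n$ is bounded above.
\end{proof}

In the remaining case we follow \cite{An} in using the distance to a Hilbert
space as the invariant. We vary it by passing to graphs of operators, as is
done in \cite{OR} for subspaces of the sum of the row and column spaces.

\begin{proposition}\label{ah_scale}
Every non-Hilbertian, asymptotically Hilbertian space $X$ with a UFDD has a
scale.
\end{proposition}

\begin{proof}
We may assume that the decomposition is $1$-unconditional. Let $K$ witness
that $X$ is asymptotically Hilbertian. Using Dvoretzky's theorem, choose
subspaces $F_1, H_1, F_2, H_2, \ldots$, supported on successive finite
intervals of the decomposition, so that:
\begin{itemize}
\item $d_n = d(F_n) \geq 2^n (K + \sum_{m < n} \dim F_m)$;
\item $\dim H_n = \dim F_n$ and $d(H_n) \leq 2$;
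\item $d(F) \leq K$ whenever $F$ lies in the closed span of the spaces
$F_m, H_m$ with $m > n$, and $\dim F \leq \dim F_n$.
\end{itemize}
Pick $U_n : F_n \to H_n$ with $\|x\|/d_n \leq \|U_n x\| \leq 2 \|x\|$. For
$0 \leq \tau < n$, put $F_n(\tau) = \{ 2^{-\tau} x + U_n x : x \in F_n \}$. The
norm of $2^{-\tau} x + U_n x$ lies between $2^{-\tau} \|x\|$ and $3\|x\|$, and
also between $\|U_n x\|$ and $(1 + 2^{-\tau} d_n) \|U_n x\|$. Therefore
$$
\tfrac13 \, 2^{-\tau} d_n \leq d(F_n(\tau)) \leq 4 \cdot 2^{-\tau} d_n .
$$

If $t \, \eks \, s$, a diagonal automorphism again maps $Y_t$ onto $Y_s$.

Suppose $Y_t \prec Y_s$. Then, for some $M$ and all $n$, $F_n(t_n)$ is
$M$-isomorphic to a subspace $F$ of $\ell_2(Y_s)$. Project $F$ to the three
summands of $\ell_2(Y_s)$ corresponding to the indices $m < n$, $m = n$ and
$m > n$. Each image is at distance at most $4 \cdot 2^{-s_n} d_n$ from a
Hilbert space. Hence
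$\frac13 2^{-t_n} d_n \leq M d(F) \leq 12 M \, 2^{-s_n} d_n$, and $s_n - t_n$
is bounded above.
\end{proof}

\section{Proofs of Theorem \ref{main} and Corollary \ref{lattices}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to find a scale in a space which embeds into $X$. Indeed, for a
scale, (1) implies (2), which implies (3), (4) and (5). By Lemma~\ref{local},
each of the last three gives $Y_t \prec Y_s \prec Y_t$, and hence (1).

If $X$ contains an unconditional basic sequence with non-Hilbertian span, we
apply Theorem~\ref{dichotomy} and Propositions \ref{wide_scale} and
\ref{ah_scale}. Suppose there is no such sequence, and let $Z \subset X$ be
non-Hilbertian, with a UFDD $(Z_n)$. For $z_n \in Z_n$, the series $\sum_n z_n$
then converges exactly when $\sum_n \|z_n\|^2 < \infty$. By the closed graph
theorem, we may identify $Z$ with $(\sum_n Z_n)_2$. In view of
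Proposition~\ref{ah_scale}, it remains to show that $Z$ is asymptotically
Hilbertian.

Suppose it is not. By compactness, for every $K$ there is a finite dimensional
$F$ with $d(F) > K^2$ which embeds almost isometrically into every tail of $Z$.
The same is then true of each $\ell_2^m(F)$. By \cite{Kw}, $d(F)$ is at most the
product of the type $2$ and cotype $2$ constants of $F$. So there are
$x_1, \ldots, x_p \in F$ such that the functions
$(\vr_1, \ldots, \vr_p) \mapsto \vr_i x_i$ in $L_2(\{-1,1\}^p, F)$, once
normalized, span a sequence lattice with $\Delta > K$. An $\ell_2$-sum of such
lattices, for $K = 1, 2, \ldots$, embeds into $Z$. This contradicts our
assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lattices}]
Clearly (1) implies (2). The relation $E_1$ of eventual equality of real
sequences is Borel reducible to $\eks$ \cite{Ro}, but not to any orbit relation
of a Borel action of a Polish group \cite{KL}. So (2) implies (3).

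To see that (3) implies (1), it suffices to check that a separable
non-Hilbertian Banach lattice $X$ satisfies the hypothesis of
Theorem~\ref{main}. This is clear if $X$ contains $c_0$. Otherwise, $X$ is an
order continuous function lattice over a probability space
\cite[Theorems 1.c.4 and 1.b.14]{LT}. Its atomic part has an unconditional
basis, so we may assume that the measure is non-atomic.

Given $K$, take a finite dimensional $F \subset X$ with $d(F) > 2K$. By order
continuity, the measure space splits into finitely many sets $B$ such that
$\|1_B x\| \leq \|x\|/2$ for all $x \in F$. For one of them, $1_B X$ is
non-Hilbertian. The space $1_{B^c} F$ is disjoint from $1_B X$, and
$d(1_{B^c} F) > K$. Repeating the argument inside $1_B X$, we get disjoint
finite dimensional subspaces $F_n$ with $d(F_n) \to \infty$. They form a UFDD
of a non-Hilbertian subspace.
\end{proof}

\section{The upper estimate: proof of Theorem \ref{sharp}}\label{upper}

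Gao, Jackson and Sar\i{} \cite{GJS} showed that local equivalence of separable
Banach spaces is Borel reducible to $\eks$. We need the analogous fact for
ultrapowers.

\begin{lemma}\label{theories}
For any separable $X$, the relation of having isomorphic ultrapowers on
$\bs(X)$ is Borel reducible to $\eks$.
\end{lemma}

\begin{proof}
Fix a countable dense family of sentences in the continuous logic of Banach
spaces. Let $\Th(Y) \in [0,1]^{\mathbb N}$ list their values in $Y$. We use the
theorems of \L o\'s and Keisler--Shelah \cite[Section 5]{BBHU}. The first says
that $\Th$ of an ultraproduct is the limit of $\Th$ of the factors. The second
says that $\Th(Y) = \Th(Z)$ if and only if $Y_\U$ and $Z_\U$ are isometric for
some $\U$. The map $\Th$ is Borel on $\bs(X)$, since suprema and infima can be
computed along a dense sequence of Borel selectors.

Let $R_n$ be the set of pairs $(\Th(Y), \Th(Z))$, where $Y$ and $Z$ are
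$n$-isomorphic Banach spaces. By taking ultraproducts, we see that the range of
$\Th$ and the sets $R_n$ are compact. By the Keisler--Shelah theorem,
$R = \bigcup_n R_n$ is transitive, and is thus a $\ks$ equivalence relation.
An iterated ultrapower is an ultrapower, so the same theorem shows that
$\Th(Y) \, R \, \Th(Z)$ exactly when $Y$ and $Z$ have isomorphic ultrapowers.
Finally, every $\ks$ equivalence relation on a Polish space is Borel reducible
to $\eks$ \cite{Ro}.
\end{proof}

The description of ultrapowers below is the one used in \cite{JLS} for
convexified Tsirelson spaces.

\begin{proof}[Proof of Theorem \ref{sharp}]
The space $X$ is non-Hilbertian and has an unconditional basis. By
Theorem~\ref{main} and Lemma~\ref{theories}, it suffices to show that
$Y, Z \in \bs(X)$ are isomorphic whenever $Y_\U$ and $Z_\U$ are.

Every $m$-dimensional subspace $F$ of $L_p$ has $d(F) \leq m^{|1/p - 1/2|}$
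\cite{Le}. Hence $X$ is asymptotically Hilbertian. As $Y$ is reflexive,
$Y_\U = Y \oplus H$, where $H$ consists of the classes of families which are
weakly null along $\U$. The space $H$ lies in the ultrapower of every tail of
$X$. So $d(F)$ is bounded over the finite dimensional $F \subset H$, and $H$ is
Hilbertian. Similarly, $Z_\U = Z \oplus H'$ with $H'$ Hilbertian.

Let $T : Y \oplus H \to Z \oplus H'$ be an isomorphism. Applying $T$ and
$T^{-1}$ alternately, we find separable subspaces $H_0 \subset H$ and
$H'_0 \subset H'$ with $T(Y \oplus H_0) = Z \oplus H'_0$. Now $Y$ contains a
small perturbation of a block sequence of the $\ell_2$-sum, and therefore a
complemented copy of $\ell_2$. Thus $Y$ is isomorphic to $Y \oplus H_0$.
Likewise, $Z$ is isomorphic to $Z \oplus H'_0$, and we are done.
\end{proof}

\end{document}
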